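\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Oish}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Push}{\textsc{Push}}
\newcommand{\Mark}{\textsc{Mark}}

\title{Optimal Fault-Tolerant Spanners\\ in Near-Linear Work and Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Edge faults are polynomially cheaper to tolerate than vertex faults: in the size of a $(2k-1)$-spanner, $f$ of them cost a factor of about $\sqrt f$ instead of $f^{1-1/k}$. So far this saving has been available only through a slow greedy algorithm. We obtain it in $\Oish(m)$ work and polylogarithmic depth, and in polylogarithmically many rounds of the CONGEST model, for weighted graphs and any number of faults. For every $k\ge 3$ our spanner has
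\[
k^{O(1)}\bigl(f^{1/2-1/(2k)}n^{1+1/k}+fn\log n\bigr)
\]
edges in expectation. For fixed $k$ this matches the lower bound implied by the girth conjecture, apart from the logarithm in the second term. The same method gives vertex fault-tolerant spanners of optimal size for every fixed $k$ in these models. This answers, for fixed stretch and up to that one logarithm, a question of Bodwin, Dinitz, and Robelle [SODA '21].
\end{abstract}

\section{Introduction}

A $t$-spanner of an undirected graph $G=(V,E)$ with positive edge weights is a subgraph $H$ on the same vertices in which
\[
d_H(u,v)\le t\cdot d_G(u,v)\qquad\text{for all }u,v\in V.
\]
The number $t$ is the \emph{stretch}. Throughout, $n=|V|$ and $m=|E|$. Spanners originated in distributed computing \cite{PS89,PU89}, where a network replaces its own topology by a sparse one, so both their size and the cost of finding them matter.

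Without faults, both are well understood. The greedy algorithm gives stretch $2k-1$ with $O(n^{1+1/k})$ edges \cite{ADDJS93}, and the girth conjecture of Erd\H{o}s \cite{Erd64} says that this cannot be improved. The clustering algorithm of Baswana and Sen \cite{BS07} loses a factor of $k$ in size, takes near-linear time, and has fast parallel and distributed implementations.

\subsection{Fault Tolerance}

The following notion, first studied for general graphs by Chechik, Langberg, Peleg, and Roditty \cite{CLPR10}, asks that the guarantee survive failures.

\begin{definition}
A subgraph $H$ is an \emph{$f$-edge fault-tolerant} ($f$-EFT) $t$-spanner of $G$ if $H\setminus F$ is a $t$-spanner of $G\setminus F$ for every set $F$ of at most $f$ edges. Letting $F$ range over sets of vertices defines \emph{$f$-vertex fault-tolerant} ($f$-VFT) spanners.
\end{definition}

Assuming the girth conjecture, the right size for vertex faults is $\Theta(f^{1-1/k}n^{1+1/k})$ \cite{BDPW18,BP19}. Bodwin, Dinitz, and Robelle \cite{BDR21}, improving on \cite{DK11,DR20}, were the first to reach it in polynomial time. They asked whether optimal size is attainable in $\Oish(m)$ time, whether it is attainable in parallel and distributed models, especially under congestion, and what the optimal size is for edge faults.

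Later work has treated speed and edge faults separately (Table~\ref{tab:prior}). Parter \cite{Par22} gave fast sequential, parallel, and distributed algorithms that come within polylogarithmic factors of the vertex bound. Her spanners tolerate edge faults too, but for $k\ge3$ they are polynomially larger than necessary. Indeed, the lower bound for edge faults when $k\ge3$ is only
\begin{equation}\label{eq:lb}
\Omega\bigl(f^{1/2-1/(2k)}n^{1+1/k}+fn\bigr),
\end{equation}
again assuming the girth conjecture, which is known for $k=3,5$ \cite{BDPW18,BDR22}. Bodwin, Dinitz, and Robelle \cite{BDR22} matched \eqref{eq:lb} for fixed odd $k$, and came within a factor $f^{1/(2k)}$ for fixed even $k$. Their algorithm examines the edges one at a time and runs up to $f+1$ graph searches for each. To our knowledge, no near-linear-time or polylogarithmic-round CONGEST algorithm has improved on the vertex exponent $1-1/k$.

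\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{llll}
\toprule
\textbf{Spanner size} & \textbf{Runtime} & \textbf{Rounds} & \textbf{Citation}\\
\midrule
$O(fn^{1+1/k})$ & $\Oish(fm)$ & $\Oish(f)$ & \cite{CLPR10,BS07}\\
$O(f^{1-1/k}n^{1+1/k})$ & $\Oish(f^{1-1/k}n^{2+1/k}+mf^2)$ & & \cite{BDR21}\\
$\Oish(f^{1-1/k}n^{1+1/k})$ & $\Oish(m)$ & $\Oish(1)$ & \cite{Par22}\\
$O(f^{1/2}n^{1+1/k}+fn)$, even $k$ & polynomial & & \cite{BDR22}\\
$O(f^{1/2-1/(2k)}n^{1+1/k}+fn)$, odd $k$ & polynomial & & \cite{BDR22}\\
$O(f^{1/2-1/(2k)}n^{1+1/k}+fn\log n)$ & $\Oish(m)$ & $\Oish(1)$ & \textbf{this paper}\\
\bottomrule
\end{tabular}
\caption{Constructions of $f$-EFT $(2k-1)$-spanners of weighted graphs for fixed $k\ge3$. Rounds are in the CONGEST model.}\label{tab:prior}
\end{table}

\subsection{Our Results and Techniques}

Our main result obtains the small size and the fast running time together.

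\begin{theorem}\label{thm:edge}
For $3\le k\le\log n$ and $1\le f\le n$, there is a randomized algorithm that with high probability returns an $f$-EFT $(2k-1)$-spanner of a given simple weighted graph. The expected size of its output is
\[
k^{O(1)}\bigl(f^{1/2-1/(2k)}n^{1+1/k}+fn\log n\bigr).
\]
It can be run in $\Oish(m)$ work and $\Oish(1)$ depth on a PRAM, hence in $\Oish(m)$ sequential time, or in $O(k^3\log^3n)$ rounds of the CONGEST model.
\end{theorem}

\begin{theorem}\label{thm:vertex}
For $2\le k\le\log n$ and $1\le f\le n$, the same holds for $f$-VFT $(2k-1)$-spanners, with expected size $k^{O(1)}f^{1-1/k}n^{1+1/k}$.
\end{theorem}

Fix $k$. Theorem~\ref{thm:edge} is within a constant factor of \eqref{eq:lb} whenever $f\le n^{2/(k+1)}/\log^2n$, and within $O(\log n)$ for larger $f$. In the first range it improves on all earlier near-linear-time constructions by a factor of $\Omega(f^{1/2-1/(2k)})$. For even $k\ge4$ it also improves the size bound of \cite{BDR22}, which was conjectured there to be tight. Theorem~\ref{thm:vertex} is a smaller step: it removes the polylogarithmic loss in size from \cite{Par22}. Its spanners also tolerate $f$ edge faults, which covers $k=2$, where the edge and vertex lower bounds agree \cite{BDPW18}.

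\paragraph{Additional Properties.} Every omitted edge gets $f+1$ disjoint short replacement paths. Weights are used only through comparisons. Unlike the result of \cite{BDR21}, our bounds lose factors of $k$, and their optimality rests on the girth conjecture.

\subsubsection{Removing the Faults}

Suppose a random subgraph $J$ contains each fixed edge with probability well below $1/f$, and yet often contains a short replacement path for $e$. Then about $f+\log n$ independent copies of $J$ contain $f+1$ disjoint such paths. A few further copies are enough to recognize the edges $e$ that are often replaced, and we discard those. So it suffices to find a distribution on subgraphs, with small edge probabilities, that replaces a fair fraction of all edges. Testing an edge on a few random subgraphs is the central idea of \cite{BDR21}, building on \cite{DK11}. Sampling edges in order to discard others follows Karger, Klein, and Tarjan \cite{KKT95}. Section~\ref{sec:outer} gives the reduction.

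\subsubsection{Growing Two Steps at a Time}

Consider a $\Delta$-regular graph. As in \cite{BS07}, we label vertices by nearby centers and repeatedly thin out the centers. Here, however, a label travels \emph{two} edges between thinnings, and only the first must lie in a sample of rate $p\approx1/f$. The second is rarely used anyway, because few vertices have a surviving label to pass on. If a vertex sees about $p\Delta^2$ distinct labels, we can thin by that factor. If it sees far fewer, the repeated labels supply replacement paths. Starting from $n/\Delta$ centers at radius one, we run out of centers at radius $k$ once $\Delta(p\Delta^2)^{(k-1)/2}\approx n$. This is the degree in \eqref{eq:lb}.

With weights, the labels must follow paths that alternate between heavy and light edges. Such paths are the objects counted in \cite{BDR22}. We also need the heavy edges to increase along the path, and we give a local rule that organizes almost all edges into a nearly regular network of such paths.

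For even $k$ we need half of a double step. We show that it can be taken at the start or at the end of the process: if both fail, the two sources of repetition multiply and many edges are replaceable. This is a counting analogue of the concavity of random walk entropy \cite{KV83}. Section~\ref{sec:edge} treats edge faults, and Section~\ref{sec:vertex} the simpler case of vertex faults.

\subsubsection{Avoiding Congestion}

To learn which of its edges are replaced in $J$, a vertex would have to send $\Delta$ queries to one sampled neighbor. But we only need the probability of replacement for each edge separately. We can therefore let the sampled neighbor depend on the label being queried. This preserves each of those probabilities and spreads the queries over $\Delta$ edges. Section~\ref{sec:time} gives the details.

\section{Preliminaries and Notation}

Graphs are simple and have no isolated vertices. The notation $\Oish$ hides powers of $\log n$, and \emph{with high probability} means with probability $1-n^{-c}$ for any desired constant $c$. We order edges by weight, breaking ties by identifiers, and write $e'\prec e$ when $e'$ is \emph{lighter}. In the CONGEST model the vertices know $n,k,f$ and exchange $O(\log n)$ bits over each edge in each round. A weight or identifier fits in one message, and each vertex must learn which of its edges are in the output.

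Besides Chernoff bounds, we will often use
\begin{equation}\label{eq:half}
1-(1-x)^t\ \ge\ 1-e^{-xt}\ \ge\ xt/2\qquad(0\le x\le1,\ t\ge0,\ xt\le1).
\end{equation}

A \emph{detour} for $e=(u,v)$ is a walk from $u$ to $v$ with at most $2k-1$ edges, all lighter than $e$. Its \emph{interior} is its set of vertices other than $u$ and $v$. Detours for $e$ with disjoint interiors are edge-disjoint.

\begin{lemma}\label{lem:structure}
If every edge of $G$ outside $H$ has $f+1$ edge-disjoint detours in $H$, then $H$ is an $f$-EFT $(2k-1)$-spanner. If these detours have disjoint interiors, then $H$ is also an $f$-VFT $(2k-1)$-spanner.
\end{lemma}
\begin{proof}
On a shortest path in $G\setminus F$, replace each edge outside $H$ by one of its detours that avoids $F$.
\end{proof}

The next lemma is a version of the sampling argument of \cite{KKT95}.

\begin{lemma}\label{lem:sample}
Let $D$ be an ordered set whose elements carry tags, and let $P$ contain each element independently with probability $p$. Call an element \emph{fresh} if no earlier element of $P$ has the same tag.
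\begin{enumerate}
\item[(a)] The expected number of fresh elements with a given tag is at most $1/p$.
\item[(b)] Fix an integer $L\ge1$. Let $Y$ be the number of fresh elements if $P$ carries fewer than $L$ distinct tags, and let $Y=0$ otherwise. Then $\E Y\le L/p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Reveal $P$ in order. Whether an element is fresh is known before its own coin is tossed, and each fresh element that joins $P$ brings a new tag. The two counts are therefore dominated by the number of tosses up to the first success and up to the $L$th success, respectively.
\end{proof}

\section{From Random Subgraphs to Fault-Tolerant Spanners}\label{sec:outer}

Set
\[
\eps=\frac1{200k},\qquad T=\frac8\eps,\qquad \eta=\frac{\eps}{64k^2f}.
\]
A \emph{scale} is a power of two $\Delta\le2n$. It determines two more parameters:
\begin{align*}
K&=\Bigl\lceil\bigl(n/(\eps^2\Delta)\bigr)^{2/(k-1)}\Bigr\rceil, & p&=K/(\eps^2\Delta^2) &&\text{for edge faults,}\\
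K&=\Bigl\lceil\bigl(n/(\eps^2\Delta)\bigr)^{1/(k-1)}\Bigr\rceil, & p&=K/(\eps^2\Delta) &&\text{for vertex faults.}
\end{align*}
The scale is \emph{admissible} if $p\le\eta$ and $1/(\eps^2\Delta)\le\eta$.

The algorithm maintains a set $E'$ of \emph{live} edges, and we write $m'=|E'|$. A \emph{pool} $S$ contains each live edge independently with probability $p/\eta$.

\begin{definition}\label{def:trial}
A \emph{trial} is a randomized procedure that takes $E'$, an admissible scale, and a pool. It outputs a set $J\subseteq E'$ and \emph{marks} some live edges. For vertex faults it also designates some vertices as \emph{relays}. We require the following.
\begin{enumerate}
\item[(T1)] Every marked edge has a detour in $J$. For vertex faults, the interior of this detour consists of relays.
\item[(T2)] For every fixed pool, each edge is in $J$, and each vertex is a relay, with probability at most $4k\eta$. Each edge outside the pool is in $J$ with probability at most $3k/(\eps^2\Delta)$.
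\item[(T3)] If $m'\ge T^2n\Delta$, then the expected number of marked edges, over both the pool and the trial, is at least $\eps m'$.
\end{enumerate}
\end{definition}

We construct trials in the next two sections. Algorithm~\ref{alg:outer} turns them into spanners; in it, $C$ is a sufficiently large integer constant.

\begin{algorithm}[ht]
\caption{Fault-tolerant $(2k-1)$-spanner}\label{alg:outer}
\begin{algorithmic}[1]
\STATE $H\gets\emptyset$, \ $E'\gets E$, \ $\Delta\gets$ the least power of two that is at least $n$
\WHILE{$\Delta$ is admissible}
  \FOR{$T$ iterations}
    \STATE Draw a pool $S\subseteq E'$ and add it to $H$
    \STATE Run $R=C(f+\lceil\log n\rceil)/\eps$ independent \emph{building} trials, and add their outputs to $H$
    \STATE Run $C\lceil\log n\rceil/\eps$ independent \emph{testing} trials
    \STATE Remove from $E'$ each edge marked in at least a $3\eps/8$ fraction of the testing trials
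  \ENDFOR
  \STATE $\Delta\gets\Delta/2$
\ENDWHILE
\RETURN $H\cup E'$
\end{algorithmic}
\end{algorithm}

Within an iteration, let $\pi(e)$ be the probability that a trial marks $e$, given the pool. By Chernoff bounds, with high probability every edge with $\pi(e)\ge\eps/2$ is removed and no edge with $\pi(e)<\eps/4$ is removed.

\begin{lemma}\label{lem:correct}
With high probability, Algorithm~\ref{alg:outer} returns a $(2k-1)$-spanner that tolerates $f$ faults of the chosen type.
\end{lemma}
\begin{proof}
Fix an iteration, its pool, and an edge $e$ with $\pi(e)\ge\eps/4$. Reveal the building trials one at a time and collect disjoint detours for $e$. As long as we hold at most $f$ detours, they have fewer than $2kf$ edges. By (T2), the next trial marks $e$ and outputs none of these edges with probability at least
\[
\eps/4-2kf\cdot4k\eta=\eps/8.
\]
When this happens, (T1) gives one more disjoint detour. For vertex faults, the same calculation applies to interior vertices and relays. Since $R\eps/8\ge C(f+\log n)/8$, we collect $f+1$ detours with high probability. Take a union bound over edges and iterations, and apply Lemma~\ref{lem:structure}.
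\end{proof}

\begin{lemma}\label{lem:size}
The expected size of the output is as stated in Theorem~\ref{thm:edge} for edge faults and in Theorem~\ref{thm:vertex} for vertex faults.
\end{lemma}
\begin{proof}
Let $B=T^2n\Delta$. At least $\sum_e\pi(e)-\eps m'/2$ edges have $\pi(e)\ge\eps/2$, and each is removed with probability at least $1/2$. By (T3), an iteration with $m'\ge B$ thus removes at least $\eps m'/4$ edges in expectation. Whether or not $m'\ge B$, the number $m''$ of edges left satisfies
\[
\E[m''-B\mid E']\le(1-\eps/4)(m'-B).
\]
As $(1-\eps/4)^T\le1/3$, a scale that begins with $\E m'\le4B$ ends with $\E m'\le2B$. By induction, $\E m'\le4T^2n\Delta$ throughout.

Let $\Delta_*$ be the final, inadmissible value of $\Delta$. The edges still live at the end number $k^{O(1)}n\Delta_*$ in expectation. By (T2), the building trials of one iteration add
\[
R\cdot\frac{3k}{\eps^2\Delta}\cdot4T^2n\Delta=k^{O(1)}(f+\log n)n
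\]
edges outside the pool, at most, in expectation. Admissible scales are at least $f$, so there are at most $T\log(4n/f)$ iterations.

A pool at scale $\Delta$ has expected size at most $4T^2n\Delta p/\eta$. At the last scale used, $\Delta_0=2\Delta_*$, we have $p\le\eta$. The ceiling in $K$ costs at most a factor of two, so for both fault types
\[
\Delta p/\eta\le2\Delta_0(\Delta_0/\Delta)^{1/k}\qquad(\Delta\ge\Delta_0).
\]
These bounds sum to $O(k\Delta_0)$ over all scales. The expected size of the output is therefore
\begin{equation}\label{eq:size}
k^{O(1)}\,n\bigl(\Delta_*+(f+\log n)\log(4n/f)\bigr).
\end{equation}

For edge faults, inadmissibility means that $\Delta_*\le k^{O(1)}f$ or $\Delta_*^2\le k^{O(1)}f(n/\Delta_*)^{2/(k-1)}$. Hence $\Delta_*\le k^{O(1)}(f+f^{1/2-1/(2k)}n^{1/k})$. For vertex faults it means that $\Delta_*\le k^{O(1)}f(n/\Delta_*)^{1/(k-1)}$, and so $\Delta_*\le k^{O(1)}f^{1-1/k}n^{1/k}$. Substitute into \eqref{eq:size}, using $\log^2n=O(k^2n^{1/k})$ and, for vertex faults, $\log(4n/f)=O(k(n/f)^{1/k})$.
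\end{proof}

\section{A Trial for Edge Faults}\label{sec:edge}

In this section $k\ge3$, the scale $\Delta$ is admissible, and all edges mentioned are live.

\subsection{The Network}

To \emph{cut} a set of edges into pieces of size $s$ means to sort it from lightest to heaviest and split it into consecutive runs of $s$ edges, the last of which may be shorter.
\begin{enumerate}
\item Each vertex cuts its incident edges into \emph{batches} of size $T\Delta$. An edge lies in two batches. Its \emph{owner} is the one whose last edge is lighter, with ties broken by vertex identifier.
\item Each batch cuts the edges it owns into \emph{hubs} of size $\Delta$. These hubs \emph{sit at} the vertex of the batch. Predecessors and successors of hubs are taken within a batch.
\item Each vertex cuts those incident edges that are owned at their other endpoint into \emph{ports} of size $\Delta$. These ports sit at that vertex.
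\end{enumerate}
Hubs and ports are the two \emph{sides} of the network, and we call them all \emph{states}. Every edge $e$ belongs to one hub $h$ and one port $z$, which sit at its two endpoints. It gives rise to
\begin{itemize}
\item a \emph{heavy arc} from $z$ to $h$, which we identify with $e$; and
\item a \emph{light arc} from the successor of $h$ to the port $T+1$ places after $z$ at the same vertex, if both exist.
\end{itemize}
Each state meets at most $\Delta$ arcs of each kind. Since $G$ is simple, the other ends of the arcs of one kind at a state sit at distinct vertices.

\begin{lemma}\label{lem:order}
Suppose that the light arc of an edge $a$ goes from hub $h$ to port $z$. Then $a\prec e\prec e'$ for all $e\in h$ and $e'\in z$.
\end{lemma}
\begin{proof}
The edge $a$ lies in the predecessor of $h$, so $a\prec e$. Let $Q$ be the owner of $a$, which contains $e$. Let $Q'$ be the other batch containing $a$. At the vertex of $Q'$ there are $T$ full ports between $a$ and $e'$, so $e'$ lies in a batch after $Q'$. The last edge of $Q$ is no heavier than the last edge of $Q'$, and hence $e\prec e'$.
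\end{proof}

\subsection{The Algorithm}

A \emph{labeling} assigns a vertex of $G$, its \emph{label}, to some of the states on one side. The labelings $\mathrm{id}_{\rm hub}$ and $\mathrm{id}_{\rm port}$ give each state of their side the vertex at which it sits. We use two subroutines, with fresh randomness in each call.

\paragraph{The subroutine $\Push(c,\alpha,\beta)$.} Each label is \emph{kept} independently with probability $\alpha$. Each arc that leaves a state with a kept label is \emph{used} independently with probability $\beta$, and the edges of used arcs are added to $J$. Each state entered by a used arc takes the label of the tail of the lightest such arc. If these states are ports, then at each vertex all labeled ports switch to the label of the first labeled port there. The resulting labeling is returned.

\paragraph{The subroutine $\Mark(c)$.} First we assign \emph{tags} to heavy arcs. If $c$ labels ports, the tag of a heavy arc is the label of its port. If $c$ labels hubs, the tag is the label of the \emph{predecessor} of its hub. If there is no such label, the arc is untagged.

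For a state $z$ on the side of $c$, let $D(z)$ be the set of heavy arcs that meet a state joined to $z$ by a light arc. Thus $|D(z)|\le\Delta^2$. Let $P$ contain each pool edge independently with probability $\eta$. We say that $z$ is a \emph{witness} for a tagged arc $e\in D(z)$ if $D(z)\cap P$ contains a lighter arc with the same tag.

Let $Z$ contain each state on the side of $c$ independently with probability $1/\Delta$. Add to $J$ the edges of $P$ and the edges of all light arcs that meet $Z$. Mark every edge that has a witness in $Z$.

\medskip
The trial is Algorithm~\ref{alg:trial}, where $\mu=\Delta/\sqrt K=1/(\eps\sqrt p)\ge1$.

\begin{algorithm}[ht]
\caption{Trial for edge faults}\label{alg:trial}
\begin{algorithmic}[1]
\STATE $J\gets\emptyset$
\STATE $c_1\gets\Push(\mathrm{id}_{\rm hub},\,1/(\eps\Delta),\,1)$
\STATE $c_2\gets\Push\bigl(\Push(\mathrm{id}_{\rm port},\,1/(\Delta\sqrt K),\,1/\mu),\,1,\,1\bigr)$
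\FOR{$j=1$ \TO $k-2$}
  \STATE $\Mark(c_j)$
  \STATE $c_{j+2}\gets\Push\bigl(\Push(c_j,\,1/K,\,p),\,1,\,1\bigr)$
\ENDFOR
\IF{$k$ is even}
  \STATE $b\gets\Push(c_{k-3},\,1/\sqrt K,\,1/\mu)$
  \STATE $\Mark(b)$
\ENDIF
\RETURN $J$
\end{algorithmic}
\end{algorithm}

Each $c_j$ labels ports, while $b$ labels hubs.

\begin{lemma}\label{lem:T1}
Algorithm~\ref{alg:trial} satisfies (T1).
\end{lemma}
\begin{proof}
Say that a labeling has \emph{radius $j$} if each labeled state has a walk of at most $j$ edges in $J$ from its vertex to its label, subject to the following condition. For a port, the edges of the walk are lighter than every edge of the port. For a hub, they are no heavier than the last edge of the hub.

The identity labelings have radius $0$, and $\Push$ adds one to the radius. For heavy arcs this is immediate, and for light arcs it follows from Lemma~\ref{lem:order}. A walk that is valid for a port is valid for all later ports at the same vertex, so the final switch of labels is harmless. Thus $c_j$ has radius $j$ and $b$ has radius $k-2$. Every call to $\Mark$ has an argument of radius at most $k-2$.

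Suppose $z\in Z$ is a witness for $e$, because of the arc $e'\in P$ with $e'\prec e$. Let $a$ and $a'$ be the edges of the light arcs that join $z$ to $e$ and to $e'$. On either side, Lemma~\ref{lem:order} gives $a\prec e$ and $a'\prec e'$. Start at the end of $e$ met by the first of these light arcs, and walk along $a$, $a'$, and $e'$. Continue to the common tag, and from there to the other end of $e$. These last two walks use edges lighter than $e'$ and $e$ respectively; for hub labels, this is why tags are read from the predecessor. The whole walk lies in $J$ and has at most $3+2(k-2)=2k-1$ edges.
\end{proof}

\begin{lemma}\label{lem:T2}
Algorithm~\ref{alg:trial} satisfies (T2).
\end{lemma}
\begin{proof}
The calls that produce $c_1$ and $b$ use a given arc with probability at most $1/(\eps\Delta)$ and $1/\Delta$. In each nested pair of calls, the inner call uses a given arc with probability at most $\alpha\beta\le1/(\eps\Delta)^2$. A given hub is then labeled with probability at most $1/(\eps^2\Delta)$, and this bounds the probability that the outer call uses a given arc. So each of the at most $2k$ calls to $\Push$ adds a given edge with probability at most $1/(\eps^2\Delta)\le\eta$.

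Each of the fewer than $k$ calls to $\Mark$ adds a given edge through $Z$ with probability at most $1/\Delta$. It adds the edge through $P$ with probability $\eta$ if the edge is in the pool, and never otherwise. Summing gives both bounds.
\end{proof}

\subsection{Many Edges Are Marked}

It remains to prove (T3), so assume $m'\ge T^2n\Delta$. Let $N$ be the number of states on the larger side; clearly $N\Delta\ge m'$.

\begin{lemma}\label{lem:regular}
There are at least $(1-\eps)N\Delta$ arcs of each kind. All but at most $\eps N$ hubs have a successor of size $\Delta$.
\end{lemma}
\begin{proof}
The number of batches is at most $2m'/(T\Delta)+n\le3m'/(T\Delta)$. Each batch has at most one short hub and each vertex has at most one short port, so $N\Delta\le(1+3/T)m'$. There are $m'$ heavy arcs. An edge lacks a light arc only if it is in the last hub of a batch or in one of the last $T+1$ ports at a vertex. This accounts for at most $3m'/T+(T+1)\Delta n\le5m'/T$ edges. The first claim follows from $(1-5/T)/(1+3/T)\ge1-\eps$. For the second, each batch has at most two exceptional hubs, and $6m'/(T\Delta)\le\eps N$.
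\end{proof}

For the analysis only, add dummy states and dummy arcs, allowing parallel arcs, so that each side has $N$ states and every state meets exactly $\Delta$ arcs of each kind. Dummy states are unlabeled. A \em{}\emph{wedge} at a state $z$ consists of a light arc at $z$ and a heavy arc at its other end. It is \emph{real} if neither arc is a dummy. The real wedges at $z$ correspond bijectively to the arcs of $D(z)$, and they inherit the tags of these arcs.

To choose a \emph{random wedge} on a given side, pick $z$ uniformly and then one of its $\Delta^2$ wedges uniformly. By regularity, each state and each arc of this wedge is uniformly distributed. In particular, it is real with probability at least $1-2\eps$.

Write $\theta N\Delta$ for the expected number of marked edges, and $\lambda_jN$ for the expected number of ports labeled by $c_j$. From now on probabilities include the choice of the pool. In any one call to $\Mark$, the set $P$ is then an independent sample of rate $p$. It is also independent of the labelings, because $\Push$ ignores the pool.

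\begin{lemma}\label{lem:witness}
In any call $\Mark(c)$, a random wedge on the side of $c$ is real, tagged, and has $z$ as a witness for its heavy arc with probability at most $2\theta$.
\end{lemma}
\begin{proof}
An edge with $g$ witnesses has $g\le\Delta$, so by \eqref{eq:half} it is marked with probability at least $g/(2\Delta)$. The expected number of wedges in question is therefore at most $2\Delta\cdot\theta N\Delta$, out of $N\Delta^2$.
\end{proof}

Note that $z$ fails to be a witness for a tagged arc of $D(z)$ exactly when that arc is fresh in $D(z)$, in the sense of Lemma~\ref{lem:sample}.

\begin{lemma}\label{lem:grow}
We have $\lambda_1\ge1-2\eps$, $\lambda_k\le\eps$, and $\lambda_{j+2}\ge\lambda_j-4\eps-2\theta$ for $1\le j\le k-2$. For even $k$, the expected number of distinct labels in $b$ is at most $\eps K$.
\end{lemma}
\begin{proof}
A port with $g$ real light arcs is unlabeled in $c_1$ with probability at most $e^{-g/(\eps\Delta)}$. By convexity this is at most $(1-g/\Delta)+e^{-1/\eps}$. Averaging over ports and using Lemma~\ref{lem:regular} gives $\lambda_1\ge1-2\eps$.

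A label survives only if it is kept by every call along the way. The expected number of distinct labels in $c_j$ is therefore at most $n/(\eps\Delta K^{(j-1)/2})$, and in $b$ at most $n/(\eps\Delta K^{(k-3)/2})$. By the choice of $K$ we have $\Delta K^{(k-1)/2}\ge n/\eps^2$. So $b$ has at most $\eps K$ labels in expectation, and $c_k$ has any label at all with probability at most $\eps$.

For the recurrence, let $L=K/\eps$ and consider $\Mark(c_j)$. Call a port $z$ \emph{rich} if $D(z)\cap P$ carries at least $L$ distinct tags. A random wedge is real and tagged with probability at least $\lambda_j-2\eps$. In that event, either $z$ is a witness, or $z$ is rich, or the heavy arc is fresh and $z$ is not rich. By Lemmas~\ref{lem:witness} and~\ref{lem:sample}(b),
\[
\lambda_j-2\eps\ \le\ 2\theta+\Pr[z\text{ is rich}]+\frac{L}{p\Delta^2}\ =\ 2\theta+\Pr[z\text{ is rich}]+\eps.
\]
We may generate $c_{j+2}$ by drawing another sample $P'$ of heavy arcs at rate $p$ and keeping each label with probability $1/K$. The port $z$ is labeled if an arc of $D(z)\cap P'$ has a kept tag. If there are at least $L$ distinct tags on these arcs, this fails with probability at most $e^{-L/K}\le\eps$. Given $c_j$, the sets $P$ and $P'$ have the same distribution. Hence $\Pr[z\text{ is rich}]\le\lambda_{j+2}+\eps$.
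\end{proof}

\begin{lemma}\label{lem:T3}
Algorithm~\ref{alg:trial} satisfies (T3).
\end{lemma}
\begin{proof}
Since $N\Delta\ge m'$, it suffices to show $\theta\ge\eps$. Suppose that $\theta<\eps$. Each application of the recurrence then loses at most $6\eps$, so
\begin{equation}\label{eq:chain}
\lambda_j\ge\lambda_i-3k\eps=\lambda_i-3/200\qquad(1\le i\le j\le k,\ i\equiv j\bmod2).
\end{equation}
For odd $k$, this already contradicts $\lambda_1\ge1-2\eps$ and $\lambda_k\le\eps$.

Now let $k$ be even, so that $\eps\le1/800$. Divide the real wedges at ports into \emph{classes}: the class $(x,z)$ contains the wedges at $z$ whose heavy arc leaves a port sitting at vertex $x$. Wedges in one class pass through distinct hubs. Call a class \emph{thin} if it has at most $\mu$ members. Next, tag the heavy arcs according to $c_{k-3}$. Call a tagged arc \emph{rare} if at most $\mu$ heavy arcs at its hub carry its tag. Define
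\begin{align*}
\sigma_1&=\Pr[\text{a random wedge at a port is real and lies in a thin class}],\\
\sigma_2&=\Pr[\text{a uniformly random heavy arc is real and rare}].
\end{align*}

\emph{Case 1: $\sigma_1\ge1/10$.} Consider the construction of $c_2$. If the class $(x,z)$ has $t\le\mu$ members, then by \eqref{eq:half} one of their heavy arcs is used with probability at least
\[
\frac1{\Delta\sqrt K}\cdot\frac t{2\mu}=\frac t{2\Delta^2}.
\]
These events are independent for different $x$, and any one of them causes $z$ to be labeled. So a port with $g$ wedges in thin classes is labeled with probability at least $1-e^{-g/(2\Delta^2)}\ge g/(4\Delta^2)$. Thus $\lambda_2\ge\sigma_1/4\ge1/40$. Then \eqref{eq:chain} gives $\lambda_k\ge1/100>\eps$, a contradiction.

\emph{Case 2: $\sigma_2\ge1/10$.} Consider the construction of $b$. If a tag occurs on $t\le\mu$ heavy arcs at a hub, one of them is used with probability at least $t/(2\mu\sqrt K)=t/(2\Delta)$, independently for different tags. As in Case 1, the expected number of hubs labeled by $b$ is at least $\sigma_2N/4\ge N/40$.

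Now use the tags of $\Mark(b)$. By Lemma~\ref{lem:regular}, a random heavy arc is real and tagged with probability at least $1/40-\eps$. A random wedge at a hub is thus real and tagged with probability at least $1/40-2\eps$. By Lemmas~\ref{lem:sample}(a) and~\ref{lem:grow}, each $D(z)$ contains at most $\eps K/p=\eps^3\Delta^2$ fresh arcs in expectation. Lemma~\ref{lem:witness} yields $2\theta\ge1/40-2\eps-\eps^3>2\eps$, a contradiction.

\emph{Case 3: $\sigma_1,\sigma_2<1/10$.} Use the tags of $\Mark(c_{k-3})$ and a random wedge at a port. Call a real wedge \emph{good} if its heavy arc is tagged and not rare, and \emph{bad} otherwise. By \eqref{eq:chain} we have $1-\lambda_{k-3}\le2\eps+3/200\le0.02$, so
\[
\Pr[\text{bad}]\le0.12\qquad\text{and}\qquad\Pr[\text{good}]\ge0.88-2\eps.
\]
A class with at most $\mu/2$ good members is thin or has more bad members than good ones. Good wedges in such classes therefore have total probability at most $0.1+0.12$. Hence with probability at least $0.6$, the wedge is good and its class $(x,z)$ has more than $\mu/2$ good members.

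All labeled ports at $x$ share one label, so these members have the same tag. They pass through distinct hubs, and each of these hubs has more than $\mu$ heavy arcs with that tag. The tag thus occurs more than $\mu^2/2$ times in $D(z)$. There are at most $2\Delta^2/\mu^2=2K$ such tags for each $z$. By Lemma~\ref{lem:sample}(a), they account for at most $2K/p=2\eps^2\Delta^2$ fresh arcs of $D(z)$ in expectation. Lemma~\ref{lem:witness} gives $2\theta\ge0.6-2\eps^2$, again a contradiction.
\end{proof}

\section{A Trial for Vertex Faults}\label{sec:vertex}

For vertex faults, labels advance one edge at a time. Each vertex cuts its live edges into \emph{blocks} of size $\Delta$. An edge gives two opposite arcs between the two blocks containing it. A labeling assigns labels to blocks, and the tag of an arc is the label of its tail.

Using an arc adds its edge to $J$ and transmits a label. If used arcs enter a block, then the \emph{next} block at the same vertex takes the label transmitted by the lightest of them.

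To form $c_1$, select each vertex with probability $1/(\eps\Delta)$. A selected vertex becomes a relay and uses all its outgoing arcs to transmit its own name. Then do the following for $j=1,\dots,k-1$, with tags given by $c_j$.
\begin{enumerate}
\item Draw independent vertex sets $W$ and $W'$, each at rate $\eta$, and make their members relays.
\item Let $P$ consist of the arcs of pool edges whose tails sit in $W$, and add their edges to $J$. Mark an edge if one of its arcs is tagged and enters the same block as a lighter arc of $P$ with the same tag.
\item Keep each label with probability $1/K$. Each arc with a kept tag and a tail sitting in $W'$ is used with probability $p/\eta$, and transmits its tag. This defines $c_{j+1}$.
\end{enumerate}

\begin{lemma}\label{lem:vtrial}
This procedure is a trial for vertex faults.
\end{lemma}
\begin{proof}
By induction, a block labeled by $c_j$ has a walk of at most $j$ edges in $J$ from its vertex to its label. The edges of this walk are lighter than those of the block, and every vertex after the first is a relay. Suppose the arc $x\to u$ causes a mark because of $x'\to u$. Walk from $u$ to $x'$, on to the common tag, and then to $x$. This is a detour with at most $2j+1\le2k-1$ edges whose interior consists of relays, which proves (T1).

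A vertex is a relay with probability at most $2k\eta$, and every edge of $J$ has a relay endpoint. An edge outside the pool is in $J$ with probability at most $2(1/(\eps\Delta)+(k-1)p/K)\le2k/(\eps^2\Delta)$. This proves (T2).

For (T3), assume $m'\ge T^2n\Delta$, so that $2n\Delta\le\eps m'$ and the number $N$ of blocks satisfies $N\Delta\le3m'$. Let $X$ be the expected number of marked edges, and $t_j$ the expected number of arcs tagged by $c_j$. In forming $c_1$, a full block receives a used arc with probability at least $1-e^{-1/\eps}$. Hence $t_1\ge(1-\eps)(2m'-n\Delta)\ge m'$. The expected number of labels in $c_k$ is at most $n/(\eps\Delta K^{k-1})\le\eps$, so $t_k\le2\eps m'$.

The arcs entering one block come from distinct vertices, so $P$ samples them independently at rate $p$. Call the block rich if its sampled entering arcs carry at least $L=K/\eps$ distinct tags. In expectation, at most $2X$ tagged arcs are not fresh in the block they enter. By Lemma~\ref{lem:sample}(b), at most $NL/p=\eps N\Delta$ are fresh and enter a block that is not rich.

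As in Lemma~\ref{lem:grow}, the probability that a block is rich exceeds the probability that it receives a used arc by at most $\eps$. Apart from at most two blocks per vertex, each block that receives a used arc yields $\Delta$ arcs tagged by $c_{j+1}$. So at most $t_{j+1}+2n\Delta+\eps N\Delta$ arcs enter rich blocks, in expectation. Altogether,
\[
t_j\le t_{j+1}+2X+2\eps N\Delta+2n\Delta\le t_{j+1}+2X+7\eps m'.
\]
Summing over $j$ gives $m'\le2\eps m'+2kX+7k\eps m'$, and so $X\ge m'/(4k)\ge\eps m'$.
\end{proof}

\section{Distributed and Parallel Implementation}\label{sec:time}

We now show how to run one iteration of Algorithm~\ref{alg:outer}. Both networks are built by local sorting and $O(1)$ rounds, in which the endpoints of each edge exchange the last edges of its batches and the indices of its states. A coin for an edge is tossed by one endpoint.

A label carries the $O(k)=O(\log n)$ random bits that decide whether it will be kept in later calls. These bits are drawn by its vertex, and each is consulted only in its own call. No shared randomness is needed.

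\begin{lemma}\label{lem:build}
With high probability, all $R$ building trials can be run together in $O(k\log n)$ rounds, or in $\Oish(m)$ work and $\Oish(1)$ depth.
\end{lemma}
\begin{proof}
Building trials need not compute their marks. Such a trial has $O(k)$ steps, and in each it sends $O(1)$ messages over the edges it adds to $J$ and none over other edges. Given the pool, the trials are independent. By (T2), an edge is added by at most $4k\eta R=O(\log n)$ of them in expectation. So with high probability every edge is added by $O(\log n)$ trials, and one step of all the trials takes $O(\log n)$ rounds.

For the work bound we must avoid tossing every coin. The successes in a sequence of identical independent coins can be listed by drawing geometric gaps, in batches of doubling size, and taking prefix sums. This takes $\Oish(1)$ depth and $\Oish(1+s)$ work when there are $s$ successes.

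In this way each vertex, state, and pool edge lists the trials in which it is an initial label or belongs to $W$, $W'$, $Z$, or $P$. All these events have probability at most $\eta$ per call, so the lists have length $O(\log n)$ with high probability. Likewise, a state or block holding a kept label in some trial lists the arcs that it uses. Apart from the initial labels, each such pair of a holder and a trial is created by a message. The total number of messages is $\Oish(m)$, and grouping them by recipient is a sorting problem.
\end{proof}

The testing trials are used only to estimate each $\pi(e)$ separately. We may therefore change the joint distribution of the marks within a trial, provided that each edge keeps its probability of being marked.

\begin{lemma}\label{lem:test}
Given the pool, there is a procedure that marks each edge $e$ with probability $\pi(e)$. With high probability it takes $O(k\log n)$ rounds, or $\Oish(m)$ work and $\Oish(1)$ depth.
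\end{lemma}
\begin{proof}
The labelings, tags, and sets $P$ of a single trial can be computed, and made known to both endpoints of each edge, in $O(k)$ rounds. For vertex faults, each block then finds its marks locally.

For edge faults, let every label carry an independent uniform \emph{color} in $\{1,\dots,\Delta\}$. The labelings do not depend on the colors. In each call to $\Mark$, instead of drawing $Z$, give every state a fresh uniform color. Mark an edge if it has a witness whose color equals the color of its tag.

Condition on the labelings, the sets $P$, and the colors of labels. An edge with $g$ witnesses in some call is marked by that call with probability $1-(1-1/\Delta)^g$, independently across calls. The same is true in Algorithm~\ref{alg:trial}. So the overall probability is $\pi(e)$.

To compute these marks, consider a light arc between a state $z$ on the side of the labeling and a state $y$ on the other side. First $z$ sends its color to $y$. For each distinct tag of this color on the heavy arcs at $y$, the state $y$ sends the tag, together with its lightest arc of $P$ bearing that tag, if there is one. For each tag received, $z$ takes the minimum over all its neighbors and returns it to those that asked. This minimum is the lightest arc of $D(z)\cap P$ with that tag, so $y$ learns for which of the relevant edges $z$ is a witness.

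There are at most $\Delta$ distinct tags at $y$, and each has the color of $z$ independently with probability $1/\Delta$. With high probability, each light arc therefore carries $O(\log n)$ messages per call. All local computation consists of sorting and taking minima, on $\Oish(m)$ items in total. This also gives the work and depth bounds.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:edge} and~\ref{thm:vertex}]
Lemmas~\ref{lem:T1}, \ref{lem:T2}, and~\ref{lem:T3} provide a trial for edge faults, and Lemma~\ref{lem:vtrial} provides one for vertex faults. Lemmas~\ref{lem:correct} and~\ref{lem:size} then give correctness and size. Algorithm~\ref{alg:outer} has $O(k\log n)$ iterations, each with $O(k\log n)$ testing trials. By Lemmas~\ref{lem:build} and~\ref{lem:test}, it takes $O(k^3\log^3n)$ rounds, or $\Oish(m)$ work and $\Oish(1)$ depth, with high probability. Stopping any run that exceeds these limits changes the error probability and the expected size negligibly.
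\end{proof}

\section{Conclusion and Open Questions}

We have shown that the saving of edge faults over vertex faults does not require a greedy algorithm. It can be obtained with near-linear work, in parallel, and under congestion.

Several gaps remain. The logarithm in the term $fn\log n$ arises because we rebuild the labels at every scale. Can they be reused, so as to match \eqref{eq:lb} for all $f$? We have not optimized the dependence on $k$, and it would be interesting to remove it altogether in a parallel algorithm. We also do not know how to derandomize our construction. Finally, the algorithm of \cite{BDR21} is optimal for vertex faults whether or not the girth conjecture holds. Is there a fast algorithm with that property for edge faults?

\begin{thebibliography}{ADDJS93}\small

\bibitem[ADDJS93]{ADDJS93} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete \& Computational Geometry}, 9:81--100, 1993.

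\bibitem[BDPW18]{BDPW18} G.~Bodwin, M.~Dinitz, M.~Parter, and V.~Vassilevska Williams. Optimal vertex fault tolerant spanners (for fixed stretch). In \emph{SODA}, 2018.

\bibitem[BDR21]{BDR21} G.~Bodwin, M.~Dinitz, and C.~Robelle. Optimal vertex fault-tolerant spanners in polynomial time. In \emph{SODA}, 2021.

\bibitem[BDR22]{BDR22} G.~Bodwin, M.~Dinitz, and C.~Robelle. Partially optimal edge fault-tolerant spanners. In \emph{SODA}, 2022. arXiv:2102.11360.

\bibitem[BP19]{BP19} G.~Bodwin and S.~Patel. A trivial yet optimal solution to vertex fault tolerant spanners. In \emph{PODC}, 2019.

\bibitem[BS07]{BS07} S.~Baswana and S.~Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. \emph{Random Structures \& Algorithms}, 30(4):532--563, 2007.

\bibitem[CLPR10]{CLPR10} S.~Chechik, M.~Langberg, D.~Peleg, and L.~Roditty. Fault tolerant spanners for general graphs. \emph{SIAM Journal on Computing}, 39(7):3403--3423, 2010.

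\bibitem[DK11]{DK11} M.~Dinitz and R.~Krauthgamer. Fault-tolerant spanners: better and simpler. In \emph{PODC}, 2011.

\bibitem[DR20]{DR20} M.~Dinitz and C.~Robelle. Efficient and simple algorithms for fault-tolerant spanners. In \emph{PODC}, 2020.

\bibitem[Erd64]{Erd64} P.~Erd\H{o}s. Extremal problems in graph theory. In \emph{Theory of Graphs and its Applications}, pages 29--36, 1964.

\bibitem[KKT95]{KKT95} D.~R.~Karger, P.~N.~Klein, and R.~E.~Tarjan. A randomized linear-time algorithm to find minimum spanning trees. \emph{Journal of the ACM}, 42(2):321--328, 1995.

\bibitem[KV83]{KV83} V.~A.~Kaimanovich and A.~M.~Vershik. Random walks on discrete groups: boundary and entropy. \emph{Annals of Probability}, 11(3):457--490, 1983.

\bibitem[Par22]{Par22} M.~Parter. Nearly optimal vertex fault-tolerant spanners in optimal time: sequential, distributed, and parallel. In \emph{STOC}, 2022.

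\bibitem[PS89]{PS89} D.~Peleg and A.~A.~Sch\"affer. Graph spanners. \emph{Journal of Graph Theory}, 13(1):99--116, 1989.

\bibitem[PU89]{PU89} D.~Peleg and J.~D.~Ullman. An optimal synchronizer for the hypercube. \emph{SIAM Journal on Computing}, 18(4):740--747, 1989.

\end{thebibliography}
\end{document}
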